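# A Little Randomness Goes a Long Way for Weighted Flow Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the online minimization of total weighted flow time on one machine with preemption. Let $W$, $P$ and $D$ be the ratios between the largest and smallest weight, size and density. The best known competitive ratio, with or without randomization, is $O(\log\min\{W,P,D\})$ [Bansal and Dhamdhere, 2003; Azar and Touitou, 2018]. Lindermayr (2026) proved that randomized algorithms have ratio $\Omega(\rho)$, where $\rho=\min\{\log\log W,\log\log\log P,\log\log\log D\}$.

We show that this lower bound is close to the truth by giving a randomized $O(\rho\log\rho)$-competitive algorithm. In particular, its ratio is $O(\log\log W\cdot\log\log\log W)$. This is exponentially smaller than the previous upper bound, and than the ratio of any deterministic algorithm.

The algorithm handles one weight class at a time. It draws a random price for the jobs of the class, and follows an offline optimum for this price when dividing the machine between the class and all lighter jobs. We bound the resulting loss by the slope of the optimum as a function of the price. For a geometrically distributed price, these slopes telescope.

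## 1 Introduction

We consider a single machine on which jobs arrive over time and may be preempted. Job $j$ has a release time $r_j$, a size $p_j$ and a weight $w_j$. If it completes at time $C_j$, its *flow time* is $C_j-r_j$. The goal is to minimize $\sum_j w_j(C_j-r_j)$ without knowing the future jobs.

With unit weights, the only obstacle is missing information about the sizes. Shortest Remaining Processing Time (SRPT) is optimal when they are known [Sch68], and no constant ratio is possible when they are not [MPT94]. Gupta, Kaplan, Lindermayr, Schlöter and Yingchareonthawornchai [GKLSY25] showed that very little information removes this obstacle. If each size is revealed when an $\varepsilon$ fraction of the job is left, the optimal deterministic ratio is $\lceil 1/\varepsilon\rceil$.

With weights, the problem is hard even when all sizes are known on arrival, and its competitive ratio is a long-standing question in online scheduling [PST04]. Write $W$, $P$ and $D$ for the ratios between the largest and smallest weight, size and density $w_j/p_j$. Bansal and Dhamdhere [BD07] gave an $O(\log W)$-competitive algorithm in 2003, and Azar and Touitou [AT18] obtained $O(\log\min\{W,P,D\})$. Bansal and Chan [BC09] proved that deterministic algorithms have ratio
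$$\Omega\Big(\min\Big\{\sqrt{\log W/\log\log W},\ \sqrt{\log\log P/\log\log\log P}\Big\}\Big).$$
Recently, Lindermayr [Lin26] ruled out a constant ratio for randomized algorithms too. His bound is only $\Omega(\log\log W)$ in terms of $W$, and no randomized algorithm was known to beat the deterministic upper bounds. This leaves the question: *does randomization help for weighted flow time, and by how much?*

### 1.1 Our Results

We show that it helps exponentially. Throughout, the adversary is oblivious, $n$ is the number of jobs, and logarithms are to base $2$.

**Theorem 1.1 (Main Theorem).** *There is a randomized online algorithm for total weighted flow time on a single machine with competitive ratio*
$$O(\log\log K\cdot\log\log\log K),\qquad\text{where } K=\max\big\{16,\ \min\{W,\ \log P,\ \log D,\ n\}\big\}.$$
*The algorithm does not need to know $W$, $P$, $D$ or $n$.*

The core of the result is the case of well-separated weights, where the second factor is not needed.

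**Theorem 1.2 (Separated Weights).** *Let $k\ge1$ and $s=\lceil\log k\rceil+1$. There is a randomized online algorithm that is $4s$-competitive on instances with at most $k$ distinct weights, any two of which differ by a factor of at least $2s$.*

**Tightness of Our Results.** Lindermayr [Lin26, Theorem 1.2] proved the following for all $W,P,D,n\ge16$. On instances whose parameters are at most these values, every randomized online algorithm has ratio $\Omega(\min\{\log\log W,\log\log\log\min\{P,D,n\}\})$. Together with Theorem 1.1, this determines the optimal ratio up to its own logarithm.

**Corollary 1.3.** *Let $W,P,D\ge16$ and $\rho=\min\{\log\log W,\log\log\log P,\log\log\log D\}$. On instances whose three ratios are at most $W$, $P$ and $D$, the optimal randomized competitive ratio is $\Omega(\rho)$ and $O(\rho\log(2\rho))$.*

We do not know whether the factor $\log(2\rho)$ is necessary. If only $n$ is bounded, a larger gap remains between Theorem 1.1 and the lower bound $\Omega(\log\log\log n)$.

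### 1.2 Our Proof Technique

**Local Competitiveness and Profiles.** Weighted flow time is the integral of the weight of the active jobs, so it suffices to bound this weight at each time. For unit weights, this can be done by comparing the work left on the largest jobs of two queues. Examples are the analysis of SRPT and the valid assignments of [GKLSY25]. With weights, no single schedule is best at all times. We therefore compare against a *profile*. For each budget $u$, it records the most work that a non-idling schedule can leave on jobs of total weight at most $u$.

**One Class at a Time.** Suppose there are $k$ separated weights, and give each job the *price* $2sw_j$, where $s\approx\log k$. Call the jobs of the largest weight $w$ *heavy* and the others *light*. We divide the machine between these two kinds of jobs, run SRPT on the heavy ones, and recurse on the light ones.

Fix a time, and let $N$ be the number of active heavy jobs. Let $L$ be the least price of light jobs that an *offline* schedule must leave active, given the machine time that the light jobs received. We show that $\mathbb E[wN+L]$ exceeds the least price of the whole instance by a factor of only $1+O(1/k)$. We can afford this loss in each of the $k$ steps.

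**A Random Price.** Let $\Phi(\theta)$ be the least price of the active jobs when each heavy job is priced at $\theta$. This function is concave, and its slope is the number of heavy jobs in an optimal solution. Our main technical statement, the *Two-Level Lemma*, gives for every $\theta$ a deterministic online rule with
$$wN+L\ \le\ \Phi(\theta)+2w\,\Phi'(\theta).$$
We choose $\theta$ among $2w,4w,\dots,2sw$, each value being twice as likely as the one before. The expectation of the right side then telescopes to about $\Phi(2sw)$.

**A Proof Idea of the Two-Level Lemma.** The rule tries to stay ready for every budget, using no more heavy jobs than the optimal solution for that budget does. These demands can conflict, because a larger budget may use fewer heavy jobs. An exchange inequality resolves a conflict at the cost of one extra light job. The difficulty is that conflicts can recur arbitrarily often. We therefore maintain the exchange inequality for the algorithm's own state as well. This keeps the total cost at one light job per heavy job of the optimal solution.

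### 1.3 An Illustrative Special Case

The following example is a simple form of the amplification step in [BC09, Lin26]. At time $0$, many light jobs of price $1$ and rapidly decreasing sizes arrive. With them comes one heavy job of large integer weight $w$, which is longer than all of them together.

For an integer $\theta$, our rule sets aside the $\theta-1$ largest light jobs. It finishes the other light jobs, then the heavy job, and then the jobs set aside.

Consider the moment when the remaining work equals the total size of the $y$ largest light jobs. Then $\Phi(\theta)=\min\{y,\theta\}$.

- If $\theta>y$, the heavy job is finished, and $wN+L=y$.
- If $\theta\le y$, a small piece of it is left, and $wN+L=w+\theta-1$.

Against a fixed $\theta$, the adversary picks $y=\theta$ and gains a factor of about $1+w/\theta$. To keep the product of $k$ such factors constant, we would need $\theta=\Omega(kw)$.

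With our distribution, conditioned on $\theta\le y$, the expected gap $y-\theta$ is large enough to pay for the heavy job. This fails only if $y$ is close to the smallest value of $\theta$, and that value has probability about $2^{-s}$.

### 1.4 Related Work

The first nontrivial online algorithm for weighted flow time is due to Chekuri, Khanna and Zhu [CKZ01]. With speed $1+\varepsilon$, Highest Density First is $O(1/\varepsilon)$-competitive [BLMP06]. The offline problem has a PTAS [ARW23].

Several of our tools have precedents. Lemma 3.1 below is the balancing argument of [BD07], which [AT18] extended to general bins. We apply it to offline optima instead of queues. Viewing the optimum at a fixed time as a covering problem follows Bansal and Pruhs [BP14].

Exponentially distributed thresholds and perturbations are familiar from ski rental [KMMO94], non-clairvoyant scheduling [KP03, BL04] and Follow the Perturbed Leader [KV05]. The adversary of [Lin26] uses checkpoint probabilities that halve, and our doubling probabilities are their counterpart on the algorithm's side.

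### 1.5 Paper Organization

Section 2 introduces streams, splitters and profiles. Section 3 defines the algorithm and states three lemmas, from which Section 4 derives the theorems. Section 5 proves the Two-Level Lemma. Section 6 proves the lemma that handles $P$, $D$ and $n$.

## 2 Preliminaries

Instances are finite, and $p_j,w_j>0$ are revealed at time $r_j\ge 0$. Job $j$ is *active* at time $t$ if $r_j\le t<C_j$. The *active weight* of a schedule is the total weight of its active jobs.

**Streams.** A *stream* $I=(J,T)$ consists of a set $J$ of jobs and a set $T$ of times at which the machine is available. The set $T$ is a finite union of intervals $[a,b)$ with $0\le a<b\le\infty$. An online algorithm learns at time $t$ whether $t\in T$.

The *volume* $V_I(t)$ is the work left on the released jobs at time $t$ by a schedule that never idles unnecessarily. It is the same for all such schedules. Write $I\setminus S=(J\setminus S,T)$. A set $S$ of released jobs is *feasible* at time $t$ if $V_{I\setminus S}(t)=0$, that is, if all other released jobs can be finished by time $t$.

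Let $\mathrm{OPT}_I(t)$ be the least weight of a feasible set. This is the least active weight of any schedule at time $t$. As a function of $t$, it is a right-continuous step function that does not increase between arrivals.

An algorithm is *locally $c$-competitive* on a class of streams if its expected active weight is at most $c\cdot\mathrm{OPT}_I(t)$ for every stream $I$ in the class and every $t$. Taking $T=[0,\infty)$ and integrating over $t$ shows that such an algorithm is $c$-competitive.

**Splitters.** Suppose each job is assigned on arrival to one of several parts $J_a$. A *splitter* is an online rule that, at each time $t\in T$ with $V_I(t)>0$, *serves* one part of positive volume. It switches between parts finitely often.

If $T_a$ is the set of times at which part $a$ is served, the splitter outputs the streams $I_a=(J_a,T_a)$, and $V_I=\sum_aV_{I_a}$. The outputs depend only on $I$ and on the splitter's own random choices. They are therefore oblivious inputs for any algorithm that we run on them.

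The history of a splitter is a finite sequence of *events*. An event is either the arrival of one job, or a *service step* in which one part is served for some time and no job arrives. We omit the time $t$ when it is clear, and mark values after an event with a prime.

**Profiles.** Suppose each job has a *price* $c_j>0$. Unless we say otherwise, prices are weights. For a set $S$ of released jobs, let $v_S=V_I-V_{I\setminus S}$. This is the work left on $S$ when $S$ has the lowest priority. The *profile* of $I$ is
$$g(u)=\max\{v_S: c(S)\le u\},\qquad u\ge0 .$$
It is non-decreasing in the *budget* $u$, with $g(0)=0$ and $g\le V_I$.

**Lemma 2.1.** *The profile has the following properties.*

1. *$g(u)=V_I$ if and only if some feasible set has price at most $u$.*
2. *When a job of price $c$ and size $p$ arrives, $g'(u)=\max\{g(u),\,g(u-c)+p\}$. The second term is present only if $u\ge c$.*
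3. *When the stream is served for time $\delta\le V_I$ and no job arrives, $g'(u)=\min\{g(u),V_I'\}$.*

*Proof.* We have $v_S=V_I$ exactly when $S$ is feasible. An arrival raises $v_S$ by $p$ if the new job is put in $S$, and leaves it unchanged otherwise. After service, $V'_I=V_I-\delta$ and $V'_{I\setminus S}=\max\{V_{I\setminus S}-\delta,0\}$, so $v_S'=\min\{v_S,V'_I\}$. ∎

## 3 The Algorithm and Analysis

### 3.1 The Building Blocks

**The Splitter BALANCE.** Serve a part $a$ with the largest $\mathrm{OPT}_{I_a}(t)$, breaking ties in a fixed order. These values change finitely often, so this is a splitter.

**The Splitter SPLIT$(\theta)$.** There are two parts, *heavy* and *light*. Every heavy job has price $\theta>0$, and the light jobs have given positive prices. The heavy jobs are processed by SRPT. The splitter keeps track of:

- the profile $g$ and volume $V$ of its input;
- the volume $V_L$ of its light output;
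- the number $N$ of active heavy jobs, and the sum $h(i)$ of the $i$ largest remaining sizes among them, where $h(i)=h(N)$ for $i\ge N$;
- a counter $\nu(u)$ for each budget $u\ge0$, initially $0$.

When a job of price $c$ and size $p$ arrives, we say that budget $u$ *takes* the job if $u\ge c$ and $g(u-c)+p>g(u)$. The counters become
$$\nu'(u)=\begin{cases}\nu(u-c)+1&\text{if $u$ takes the job and it is heavy,}\\ \nu(u-c)&\text{if $u$ takes the job and it is light,}\\ \nu(u)&\text{otherwise.}\end{cases}$$
Service steps do not change the counters. The proof of Lemma 2.1 gives the following by induction over the events:
$$\text{for every $u$, some set $S$ with exactly $\nu(u)$ heavy jobs has $c(S)\le u$ and $v_S=g(u)$.}\tag{1}$$

Call a budget $u$ *tight* if $\nu(u)<N$ and $g(u)\ge V_L+h(\nu(u))$. The rule is:

> If some budget is tight, serve the heavy part. Otherwise, serve the light part.

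We check that this is a splitter.

- If $u$ is tight, then $N\ge1$. Moreover, $u$ stays tight until the smallest heavy job completes or a job arrives, because $V_L$ and $h(\nu(u))$ do not change and their sum is at most $V$.
- If no budget is tight and $V>0$, then $V_L>0$, since otherwise $u=0$ would be tight. By (1), the gaps $V_L+h(\nu(u))-g(u)$ with $\nu(u)<N$ take finitely many values. They are positive and fall at unit rate while the light part is served.

So each arrival or heavy completion causes at most two switches.

**The Algorithm CASCADE$(s)$.** This algorithm is for streams in which distinct weights differ by a factor of at least $2s$. For each weight $w$, draw independently $a_w\in\{1,\dots,s\}$ with
$$\Pr[a_w=a]=\frac{2^{a-1}}{2^s-1}.$$
For the largest weight $w$, run SPLIT$(2a_ww)$. Its heavy jobs are those of weight $w$, and each lighter job $j$ has price $2sw_j$. Treat the light output recursively.

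The weights need not be known in advance. Until its first heavy job arrives, a splitter serves only its light part. It can thus be inserted into the chain at that moment, with its state computed from the past.

### 3.2 The Main Technical Statements

The first lemma lets us combine algorithms at the sum of their ratios. BALANCE satisfies its hypothesis with $U=\infty$.

**Lemma 3.1 (Merging Lemma).** *Let $U\in(0,\infty]$. Suppose a splitter serves part $a$ only when $\mathrm{OPT}_{I_a}\ge\min\{U,\max_b\mathrm{OPT}_{I_b}\}$. Then at every time with $\mathrm{OPT}_I<U$, all parts satisfy $\mathrm{OPT}_{I_a}\le\mathrm{OPT}_I$.*

*Proof.* Let $g$ and $g_a$ be the profiles of $I$ and $I_a$. We maintain $\sum_ag_a(u)\ge g(u)$ for all $u<U$.

When a job of weight $w$ and size $p$ arrives, the new sum is at least $\sum_ag_a(u)$. If $u\ge w$, it is also at least $\sum_a g_a(u-w)+p$. So it is at least $g'(u)$.

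Now consider a step that serves part $a$. By subdividing it, assume that all values $\mathrm{OPT}_{I_b}$ are constant until just before its end. If $u<\mathrm{OPT}_{I_a}$, then $g_a(u)<V_{I_a}$ until that point, so the sum does not change. Otherwise, the hypothesis and $u<U$ give $u\ge\mathrm{OPT}_{I_b}$ for every $b$. Then the sum equals $V_I$ before and after the step.

Finally, take $u=\mathrm{OPT}_I$. Then $\sum_ag_a(u)\ge V_I=\sum_aV_{I_a}$, so $g_a(u)=V_{I_a}$ for every $a$. ∎

The second lemma is the heart of the paper. For a stream with heavy and light jobs and $\theta\ge0$, let $\Phi_t(\theta)$ be the least price of a feasible set at time $t$ when heavy jobs have price $\theta$.

**Lemma 3.2 (Two-Level Lemma).** *Suppose all light prices are at most $G$, and run SPLIT$(\theta)$. Let $L(t)$ be the least price of a feasible set of the light output at time $t$. For every $t$, there is a feasible set attaining $\Phi_t(\theta)$ whose number $\nu^*$ of heavy jobs satisfies*
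$$N(t)\le\nu^*\qquad\text{and}\qquad L(t)\le\Phi_t(\theta)+G\nu^* .$$

The third lemma reduces the other parameters to the weight ratio.

**Lemma 3.3 (Block Lemma).** *Let $\kappa\ge1$ be an integer and $\Lambda=2^{\kappa+2}$. For $b\in\mathbb Z$, let block $b$ consist of the jobs with $\Lambda^b\le w_j<\Lambda^{b+1}$. There is a deterministic splitter into the blocks such that, on every stream with $\min\{\log P,\log D,n\}\le2^\kappa$ and at every time,*
$$\sum_b\mathrm{OPT}_{I_b}\le14\cdot\mathrm{OPT}_I .$$

## 4 Proof of the Main Theorem

In this section we assume Lemmas 3.2 and 3.3.

### 4.1 Separated Weights

Let $\beta=1/(1-2^{-s})$.

**Lemma 4.1 (Random Price Lemma).** *Run CASCADE$(s)$ on a stream $I$ whose largest weight is $w$ and whose other weights are at most $w/(2s)$. Let $N(t)$ be the number of active jobs of weight $w$, and let $I_L$ be the light output of the first splitter. For every $t$,*
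$$\mathbb E\big[\,wN(t)+2s\cdot\mathrm{OPT}_{I_L}(t)\,\big]\ \le\ \beta\cdot2s\cdot\mathrm{OPT}_I(t).$$

*Proof.* The light prices $2sw_j$ are at most $w$, so Lemma 3.2 applies with $G=w$, and $L(t)=2s\cdot\mathrm{OPT}_{I_L}(t)$. Put $F_a=\Phi_t(2aw)$ for $a=0,\dots,s$. These numbers depend only on $I$ and $t$. We have $F_0\ge0$ and $F_s=2s\cdot\mathrm{OPT}_I(t)$.

Suppose $a_w=a$, and consider the set given by Lemma 3.2. Lowering the heavy price by $2w$ lowers the price of this set by $2w\nu^*$. Hence $F_{a-1}\le F_a-2w\nu^*$, and
$$wN(t)+L(t)\ \le\ F_a+2w\nu^*\ \le\ 2F_a-F_{a-1}.$$
Averaging over $a$ gives
$$\mathbb E[wN(t)+L(t)]\ \le\ \frac{1}{2^s-1}\sum_{a=1}^s\big(2^aF_a-2^{a-1}F_{a-1}\big)\ =\ \frac{2^sF_s-F_0}{2^s-1}\ \le\ \beta F_s. \qquad\blacksquare$$

*Proof of Theorem 1.2.* We show by induction on $i$ that CASCADE$(s)$ is locally $2s\beta^i$-competitive on streams with $i$ distinct, $2s$-separated weights. The case $i=0$ is trivial.

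For $i\ge1$, condition on the draw for the largest weight $w$. This fixes the stream $I_L$ and does not affect the other draws. By induction and Lemma 4.1, the expected active weight is at most
$$\mathbb E\big[wN+2s\beta^{i-1}\mathrm{OPT}_{I_L}\big]\ \le\ \beta^{i-1}\,\mathbb E\big[wN+2s\,\mathrm{OPT}_{I_L}\big]\ \le\ 2s\beta^i\,\mathrm{OPT}_I .$$
Since $2^s\ge2k$, we have $(1-2^{-s})^k\ge1/2$. So the algorithm is locally $4s$-competitive. ∎

### 4.2 Bounded Weight Ratio

**Lemma 4.2.** *Let $\lambda\ge1$ be an integer, $s=\lceil\log(\lambda+1)\rceil+1$ and $m=\lceil\log(2s)\rceil$. There is a randomized online algorithm $\mathcal A_\lambda$ that is locally $8ms$-competitive on streams with weight ratio at most $2^\lambda$.*

*Proof.* Round each weight up to a power of two. This loses a factor of $2$ and leaves at most $\lambda+1$ distinct weights. Put the jobs of rounded weight $2^e$ in part $e\bmod m$. Within a part, distinct weights differ by a factor of at least $2^m\ge2s$.

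Using the rounded weights, run BALANCE on the $m$ parts and CASCADE$(s)$ on each output. By Lemma 3.1 and the proof of Theorem 1.2, each part has expected active weight at most $4s$ times the optimum of the rounded stream. ∎

### 4.3 Unknown Parameters

*Proof of Theorem 1.1.* Let $\kappa_i=2^{2^i}$ for $i\ge1$. When a job arrives, let $\hat W,\hat P,\hat D,\hat n$ be the parameters of the jobs seen so far, including the new one. Let $i$ be the least index with
$$\min\{\hat W,\log\hat P,\log\hat D,\hat n\}\le2^{\kappa_i}.$$
Put the job in part $(i,1)$ if $\hat W\le2^{\kappa_i}$, and in part $(i,2)$ otherwise. Run BALANCE on these parts.

Each part is a subset of the jobs seen when its last job arrived. So part $(i,1)$ has weight ratio at most $2^{\kappa_i}$, and we run $\mathcal A_{\kappa_i}$ on it. Likewise, part $(i,2)$ satisfies the hypothesis of Lemma 3.3 with $\kappa=\kappa_i$. We split it into blocks and run $\mathcal A_{\kappa_i+2}$ on each block.

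By Lemmas 4.2 and 3.3, both parts with index $i$ are scheduled with local ratio $O(i\,2^i)$. Let $i^*$ be the largest index used. By Lemma 3.1, the whole algorithm has local ratio
$$\sum_{i\le i^*}O(i\,2^i)=O(i^*2^{i^*}).$$
If $i^*>1$, then $K>2^{\kappa_{i^*-1}}$, and so $2^{i^*}<2\log\log K$. The theorem follows. ∎

## 5 The Two-Level Lemma

We now prove Lemma 3.2, using the notation of Section 3.1.

### 5.1 The Invariants

Let $\ell$ be the profile of the light output. Define
$$A(x,i)=\ell(x+Gi)+h(i).$$
This is the work that the algorithm can account for with $i$ heavy jobs and a light budget of $x+Gi$. It is non-decreasing in both arguments.

A *triple* $(y,z,j)$ consists of reals $0\le y\le z$ and an integer $j\ge0$. Its *budget* is $u=z+j\theta$.

**Lemma 5.1.** *The following hold at all times. The first is for every $u\ge0$, and the other two are for every triple $(y,z,j)$ with budget $u$.*
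$$A(u,\nu(u))\ \ge\ g(u),\tag{I1}$$
$$g(y+j\theta+G)+g(z)\ \ge\ g(y)+g(u),\tag{I2}$$
$$A(y+j\theta+G,\ \nu(u))+g(z)\ \ge\ g(y)+g(u).\tag{I3}$$

Invariant (I2) is the exchange inequality. It says that the gain from adding $j\theta$ to a large budget can also be had at a smaller budget, for an extra $G$. Invariant (I3) says that the algorithm can realize this exchange with only $\nu(u)$ heavy jobs.

*Proof of Lemma 3.2 from Lemma 5.1.* Let $u=\Phi_t(\theta)$ and $\nu^*=\nu(u)$. Then $g(u)=V$, so the set given by (1) is feasible, attains $\Phi_t(\theta)$, and has $\nu^*$ heavy jobs. By (I1),
$$\ell(u+G\nu^*)+h(\nu^*)\ \ge\ V=V_L+h(N).$$
Since $\ell\le V_L$ and $h\le h(N)$, we get $\ell(u+G\nu^*)=V_L$ and $h(\nu^*)=h(N)$. These equalities say that $L(t)\le u+G\nu^*$ and $N\le\nu^*$. ∎

We prove Lemma 5.1 by induction over the events. Initially, all terms are zero.

### 5.2 Arrivals

Suppose a job of price $c$ and size $p$ arrives. For a budget $u$, let $\bar u=u-c$ if $u$ takes the job, and $\bar u=u$ otherwise. Thus $g'(u)$ equals $g(\bar u)+p$ in the first case and $g(\bar u)$ in the second.

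To treat (I2) and (I3) together, let $B(x,u)$ stand for either $g(x)$ or $A(x,\nu(u))$. Both invariants then read
$$B(y+j\theta+G,\,u)+g(z)\ \ge\ g(y)+g(u).\tag{2}$$
Both choices of $B$ have the following properties.

- **(a)** $B'(x,u)\ge B(x,\bar u)$.
- **(b)** If $x\ge c$, and the job is light or $u$ takes it, then $B'(x,u)\ge B(x-c,\bar u)+p$.

For $g$, they follow from Lemma 2.1. For $A$ and a light job, they follow from Lemma 2.1 applied to $\ell$, since $\nu'(u)=\nu(\bar u)$. For $A$ and a heavy job, they follow from $h'(i)\ge h(i)$ and $h'(i+1)\ge h(i)+p$.

Invariant (I1) is preserved by (b) if $u$ takes the job, and by (a) otherwise. It remains to prove (2) after the arrival.

**The job is light.** If $z-y\le G$, then $y+j\theta+G\ge u$. So the first term of (2) is at least $g'(u)$, by monotonicity and the new (I1). Since also $g'(z)\ge g'(y)$, we are done.

Otherwise, $y\le z-c$. Let $z_0=z-(u-\bar u)$. Then $\bar y\le y\le z_0$, so $(\bar y,z_0,j)$ is a triple with budget $\bar u$. By induction,
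$$B(\bar y+j\theta+G,\,\bar u)+g(z_0)\ \ge\ g(\bar y)+g(\bar u).$$
Compare this with the desired inequality term by term. Neither term on the left decreases. If $y$ takes the job, the right side gains $p$, and so does the first term by (b). If $u$ takes the job, the right side gains $p$, and so does the second term, because $g'(z)\ge g(z-c)+p$.

**The job is heavy.** Now $c=\theta$. In four of the five cases, we again start from (2) for a suitable triple before the arrival.

| Budgets taking the job | Old triple | Gain on the right | Gain on the left |
|---|---|---|---|
| neither $y$ nor $u$ | $(y,z,j)$ | $0$ | nonnegative, by (a) |
| only $y$ | $(y-\theta,\,z-\theta,\,j+1)$ | $p$ | $p$ from $g'(z)\ge g(z-\theta)+p$ |
| both | $(y-\theta,\,z-\theta,\,j)$ | $2p$ | $p$ from (b), and $p$ from $g'(z)$ |
| only $u$, and $j\ge1$ | $(y,\,z,\,j-1)$ | $p$ | $p$ from (b) |

In the second row, the old triple has the same budget $u$ and the same argument $y+j\theta+G$, so (a) applies to the first term. In the last two rows, the old budget and the old argument are both smaller by $\theta$, as (b) requires.

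In the remaining case, only $u$ takes the job and $j=0$. Then $z=u$, and we must show $B'(y+G,u)\ge g'(y)=g(y)$. For $B=g$, this is monotonicity. For $B=A$, there are two subcases.

- If $y\le\bar u$, use (a) and the old (I3) for the triple $(y,\bar u,0)$.
- If $y>\bar u$, the old (I1) gives
$$A'(y+G,\ \nu(\bar u)+1)\ \ge\ A(\bar u,\nu(\bar u))+p\ \ge\ g(\bar u)+p\ =\ g'(u)\ \ge\ g'(y).$$

### 5.3 Service Steps

In a service step, $g'=\min\{g,V'\}$ and the counters do not change. Write (I2) and (I3) with the right side
$$R=g(y)+g(u)-g(z),$$
and put $R=g(u)$ for (I1). Since $y\le z$, we always have $R\le g(u)$. Truncation increases neither $g(y)$ nor $g(u)-g(z)$, so $R'\le R$. This gives a simple criterion.

**Observation 5.2.** *Each of the three inequalities survives a service step if its left side is unchanged, or is at least $g'(u)$ afterwards.*

The left side of (I2) is unchanged or becomes $V'$. So (I2) is always preserved. For (I1) and (I3), we distinguish which part is served.

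**The light part is served.** Then $A'(x,i)=\min\{A(x,i),\,V_L'+h(i)\}$. By Observation 5.2, it suffices to show $V_L'+h(\nu(u))\ge g'(u)$ for all $u$. If $\nu(u)\ge N$, the left side is $V'$. If $\nu(u)<N$, the inequality holds because $u$ is not tight before the end of the step.

**The heavy part is served.** By subdividing the step, assume that no job completes before its end. Let $N$ be the number of active heavy jobs at its start. SRPT works on the smallest of them, so $h(i)$ is unchanged for $i<N$. Hence (I1) and (I3) survive for all $u$ with $\nu(u)<N$. For the other budgets, we use the following claim.

**Claim 5.3.** *For all $x\ge0$ and $i\ge N$, we have $A'(x,i)\ge g'(x)$.*

*Proof.* Let $u_0$ be a budget that is tight at the start of the step, and let $i_0=\nu(u_0)$. Then $i\ge i_0+1$.

Suppose $x\ge u_0$. Tightness and (I1) give $\ell(u_0+Gi_0)\ge g(u_0)-h(i_0)\ge V_L$. Hence $\ell(x+Gi)=V_L$, and $A'(x,i)=V'\ge g'(x)$.

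Suppose $x<u_0$. We have $h'(i)\ge h'(i_0)=h(i_0)$, and therefore
$$A'(x,i)\ \ge\ \ell(x+G+Gi_0)+h(i_0)\ =\ A(x+G,\,i_0)\ \ge\ g(x)\ \ge\ g'(x).$$
The middle inequality is the old (I3) for the triple $(x,u_0,0)$. ∎

Now let $\nu(u)\ge N$. Claim 5.3 with $x=u$ gives (I1). With $x=y+j\theta+G$, it shows that the left side of (I3) is at least that of (I2), which we have already proved. This completes the proofs of Lemmas 5.1 and 3.2. ∎

## 6 Reduction from Sizes and Densities to Weights

We finally prove Lemma 3.3. The idea is that jobs much lighter than the current optimum can be treated as divisible.

### 6.1 Fractional Weight

The *fractional weight* of $x$ units of work of job $j$ is $xw_j/p_j$. Highest Density First (HDF) always processes an active job of largest density $w_j/p_j$, breaking ties in a fixed order. Let $\mathrm{FRAC}_I(t)$ be the fractional weight of the work that HDF has left on stream $I$ at time $t$.

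For every $d$, HDF minimizes the remaining work of density at least $d$. So it minimizes the fractional weight, as is well known [BLMP06]. In particular, $\mathrm{FRAC}_I\le\mathrm{OPT}_I$. The standard device of keeping one started job per class gives a converse.

**Lemma 6.1.** *If all weights are at most $w$ and $\lfloor\log(w_j/p_j)\rfloor$ takes at most $M$ values, then $\mathrm{OPT}_I\le2\,\mathrm{FRAC}_I+Mw$.*

*Proof.* Group the jobs into classes by this value. Always process the highest nonempty class, in order of release within the class. Each class has at most one started active job, and these weigh at most $Mw$ in total.

For every $i$, both this schedule and HDF give priority to the classes $i$ and above. So they have the same work left in each class. Densities within a class differ by a factor of at most $2$, so the unstarted jobs weigh at most $2\,\mathrm{FRAC}_I$. ∎

**The Splitter BULK$(U)$.** There are two parts, with output streams $X$ and $Y$. Simulate HDF on both. In each simulated queue, *reserve* the work that HDF would process last, up to fractional weight $U$. Call the rest *surplus*.

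If there is surplus work, serve the part that holds the densest surplus work, with ties broken as in HDF. Otherwise, act as BALANCE. Between arrivals, the surplus consists of finitely many pieces that are served in order, so this is a splitter.

**Lemma 6.2.** *At all times, BULK$(U)$ satisfies the following.*

1. *If $\mathrm{OPT}_I<U$, then $\mathrm{OPT}_X\le \mathrm{OPT}_I$ and $\mathrm{OPT}_Y\le\mathrm{OPT}_I$.*
2. *$\mathrm{FRAC}_X+\mathrm{FRAC}_Y\le\mathrm{FRAC}_I+2U$.*

*Proof.* A part with surplus has $\mathrm{OPT}\ge\mathrm{FRAC}>U$. So the first statement follows from Lemma 3.1.

For the second, let $\varphi_I(u)$ be the most work of fractional weight at most $u$ that can be selected from HDF's queue on $I$. A best selection takes the least dense work first. Hence a service step replaces $\varphi_I$ by $\min\{\varphi_I,V_I'\}$. The arrival of a job of weight $w$ and size $p$ gives
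$$\varphi'_I(u)=\max\{\varphi_I(u-\alpha w)+\alpha p\ :\ 0\le\alpha\le1,\ \alpha w\le u\}.$$
Define $\varphi_X$ and $\varphi_Y$ in the same way, and let
$$\Psi(u)=\max\{\varphi_X(U+x)+\varphi_Y(U+y)\ :\ x,y\ge0,\ x+y=u\}.$$
Equivalently, $\Psi(u)$ is all reserved work plus the most surplus work of fractional weight at most $u$. We maintain $\Psi\ge\varphi_I$.

After an arrival, the formula for $\Psi$ gives $\Psi'(u)\ge\Psi(u-\alpha w)+\alpha p$ for every admissible $\alpha$. A service step with surplus removes the densest surplus work and leaves the reserved work alone, so $\Psi'=\min\{\Psi,V_I'\}$. In a service step without surplus, $\Psi$ equals the volume throughout. So the inequality is preserved in all cases.

For $u=\mathrm{FRAC}_I$, we get $\Psi(u)\ge\varphi_I(u)=V_I$. Thus the surplus has fractional weight at most $\mathrm{FRAC}_I$. The reserved work has fractional weight at most $2U$. ∎

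### 6.2 Proof of Lemma 3.3

Let $U_b=\Lambda^{b+2}$. We chain splitters from the heaviest block down. The splitter BULK$(U_b)$ divides the stream $I_{\le b}$ of the blocks up to $b$ into $I_b$ and $I_{\le b-1}$. As in CASCADE, a splitter serves only the lighter blocks until the first job of its own block arrives. So the chain can be built online.

We first check that each block has at most $\Lambda$ density classes. It has at most $n$ and at most $\log D+2$ of them. Its density ratio is at most $P\Lambda$, so it also has at most $\log P+\kappa+4$ of them. By hypothesis, one of these bounds is at most $2^\kappa+\kappa+4\le\Lambda$. Lemma 6.1 therefore gives
$$\mathrm{OPT}_{I_b}\le2\,\mathrm{FRAC}_{I_b}+U_b.\tag{3}$$

Fix a time and let $Z=\mathrm{OPT}_I$. If $Z=0$, all volumes are zero and there is nothing to prove. Otherwise, let $b^*$ be the integer with $U_{b^*}\le Z<U_{b^*+1}$.

**Blocks above $b^*$.** Apply Lemma 6.2(1) from the top of the chain down. It gives $\mathrm{OPT}_{I_b}\le Z$ for all $b>b^*$, and $\mathrm{OPT}_{I_{\le b^*}}\le Z$. For $b\ge b^*+3$, every job of block $b$ has weight at least $U_{b^*+1}>Z$, so $\mathrm{OPT}_{I_b}=0$. The blocks above $b^*$ thus contribute at most $2Z$.

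**Blocks up to $b^*$.** We have $\sum_{b\le b^*}U_b\le2Z$ and $\mathrm{FRAC}_{I_{\le b^*}}\le Z$. Repeated use of Lemma 6.2(2) gives
$$\sum_{b\le b^*}\mathrm{FRAC}_{I_b}\ \le\ Z+2\sum_{b\le b^*}U_b\ \le\ 5Z.$$
By (3), these blocks contribute at most $12Z$. The total is at most $14Z$. ∎

## 7 Closing Remarks

We have shown that randomization improves the competitive ratio of weighted flow time exponentially, and that the lower bound of [Lin26] is nearly tight in terms of $W$, $P$ and $D$.

The remaining factor $\log\rho$ arises only in Lemma 4.2, where the weight classes are divided into separated groups. A version of the Two-Level Lemma that tolerates nearby weights could remove it. The optimal dependence on $n$ alone is also open. Our algorithm computes profiles exactly, which amounts to solving knapsack problems, and we do not know whether its guarantee can be achieved in polynomial time.

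Finally, can these bounds be extended to the $\varepsilon$-clairvoyant model of [GKLSY25], with a loss that depends only on $\varepsilon$? There, the time at which a size is revealed depends on the algorithm's random choices. The inputs of our splitters would then no longer be oblivious.
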